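\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ff}{\mathfrak f}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Fix}{Fix}

\title[Finitely presented subgroups of $F$]{Finitely presented subgroups of Thompson's group $F$ are quasi-isometrically embedded}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finitely presented subgroup of Thompson's group $F$, and more generally every subgroup of type $FP_2$, is quasi-isometrically embedded. The main step is an estimate of the word length in subgroups with finitely many orbits of certain pairs of breakpoints. As a corollary, every injective homomorphism from $F^m\times\ZZ^n$ to $F$ is a quasi-isometric embedding.
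\end{abstract}

\maketitle

The study of distortion in Thompson's group $F$ began with Burillo's construction in \cite{Bu} of quasi-isometrically embedded subgroups isomorphic to $F\times\ZZ^n$. Undistorted copies of $F^m\times\ZZ^n$ appear in \cite{GuS} and \cite{CT}, and Kodama has recently shown in \cite{Ko} that $F$ quasi-retracts onto these groups. Guba and Sapir proved in \cite{GuS} that finitely generated abelian subgroups and centralizers of elements are undistorted. Golan and Sapir proved in \cite{GoS} that the same holds for every finitely generated subgroup $H$ which is closed, meaning that it contains all the elements of $F$ that are piecewise in $H$. From this Golan deduced in \cite{Go1} that every subgroup of $F$ isomorphic to $F$ is undistorted, answering a question of Guba, Sapir and Brin.

Some hypothesis on the subgroup is needed. There are distorted finitely generated subgroups in $F$ (\cite{GuS}), and polynomial distortion of every degree occurs (\cite{Cl}, \cite{DO}).

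In this paper we prove that finite presentability is enough: \emph{every subgroup of $F$ of type $FP_2$ is quasi-isometrically embedded} (Theorem \ref{main}). Nothing else is assumed about the subgroup or about its action on the interval. The theorems of Burillo and Golan are special cases, and by the examples above $FP_2$ cannot be weakened to $FP_1$, that is, to finite generation. We do not settle the question of Bridson which motivated \cite{Bu}, whether $F$ and $F\times\ZZ$ are quasi-isometric.

The finiteness hypothesis is used only to show that certain pairs of breakpoints fall into finitely many orbits. That argument is in the spirit of the work of Bieri and Strebel on groups without free subgroups (\cite{BiS}) and of Cornulier on wreath products (\cite{Co}); for a class of closed subgroups, type $FP_2$ is characterized dynamically in \cite{Go2}. The rest of the proof is an induction on the number of these orbits, and it borrows two more ideas. The classification of dyadic intervals into finitely many types comes from the core of a subgroup, as used in \cite{GoS}. The division into a line case and a tree case is modelled on the distinction between locally moving and laminar actions in \cite{BMRT}. We prove what we need of both.

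Section 1 contains the definitions. In sections 2 and 3 we study the action on one orbital and construct the groups to which the induction is applied. Section 4 describes how to read an element from left to right, and this is used in section 5 to estimate its word length. The results on finitely presented subgroups are stated and proved in the last section.

\section{Generalities on subgroups of $F$}

We regard $F$ as the group of piecewise linear homeomorphisms of $[0,1]$ with dyadic breakpoints and slopes in $2^{\ZZ}$, acting on the left (see \cite{CFP}). The support of an element or a subgroup is the set of points that it moves, and the components of the support are its orbitals. An element has finitely many orbitals, and if its fixed points accumulate at $x$ from one side, then it is the identity near $x$ on that side. For a group $K$, we write $K_x$ and $K_A$ for the stabilizers of a point and of a set, and $\Fix(A)$ for the pointwise stabilizer of $A$ in $K$.

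An interval $[k/2^m,(k+1)/2^m]\subset[0,1]$ is called standard. It is \emph{good} for $f\in F$ if $f$ maps it affinely onto a standard interval, and \emph{bad} otherwise. Let $\|f\|$ be one plus the number of bad intervals. This is the number of leaves in the reduced tree diagram of $f$, which is comparable to the word length $|f|_F$ (\cite{Bu}, \cite{BCS}). We only need the easy inequality $\|f\|\le C(|f|_F+1)$, which follows from $\|fg\|\le\|f\|+\|g\|$. Note also that $\|f^{-1}\|=\|f\|$, that the breakpoints of $f$ lie in $2^{-\|f\|}\ZZ$, and that its slopes lie between $2^{-\|f\|}$ and $2^{\|f\|}$.

For a compact interval $J\subset[0,1]$, let $F(J)$ be the group of restrictions to $J$ of the elements of $F$ that preserve $J$. The norm of an element of $F(J)$ is the least norm of an extension. Two elements that take the same value at $p$ can be glued at $p$ to give an element of $F(J)$, provided that $p$ is dyadic or that they have the same slope there. An element is \emph{piecewise in} a subgroup $K_1$ if $J$ is a finite union of intervals on each of which it agrees with an element of $K_1$.

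Let $K$ and $N$ be subgroups of some group, and let $S\subset K$ and $\Sigma\subset N$ be finite. A word in $S\sqcup\Sigma$ is \emph{balanced} if it becomes freely trivial when the letters from $\Sigma$ are deleted. When $h$ ranges over a family of elements, each given with a number $n$, we write
$$|h|_{K,N}=O(n)$$
if there are $S$, $\Sigma$ and $C$, independent of $h$, such that $h$ is represented by a balanced word of length at most $Cn$. The groups $K$ and $N$ need not be finitely generated.

If $N$ is normal in $K$, balanced words represent elements of $N$. In this case $|h|_{K,N}=O(n)$ implies $|h|_{K',N}=O(n)$ for any $K'$ of finite index in $K$. Indeed, write $h=\prod g_i\kappa_ig_i^{-1}$, where $g_i$ is the product of the $S$-letters among the first $i$ letters and $\kappa_i\in\Sigma^{\pm1}\cup\{1\}$. Put $g_i=g_i't_i$, with $g'_i\in K'$ and $t_i$ in a finite transversal. Then $(g'_{i-1})^{-1}g_i'$ and $t_i\kappa_it_i^{-1}$ range over finite sets, and they serve as the new letters.

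An interior point $x$ of $J$ is \emph{singular} for $g\in F(J)$ if $g$ is the identity near $x$ on exactly one side. It is singular for $K\le F(J)$ if it is singular for an element of $K$. A pair $x<y$ is \emph{independent} if there are $f,g\in K$ such that $f$ is singular at $x$ and is the identity near $y$, while $g$ is singular at $y$ and is the identity near $x$. We call $K$ \emph{tame} if it has finitely many orbits of singular points and finitely many orbits of independent pairs. The number of orbits of independent pairs is denoted by $\nu(K)$.

\begin{lemma}\label{orbitals}
A tame group has finitely many orbitals.
\end{lemma}

\begin{proof}
The singular points lie in a finite union of orbitals and fixed points. The complement of its closure in the interior of $J$ consists of finitely many intervals $U$. An element which is nontrivial on $U$ has no singular point there, so it has finitely many fixed points in $U$. Hence $U$ contains finitely many orbitals.
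\end{proof}

\section{The action on an orbital}

In this section and the next, $I$ is an open interval and $K\le F(\bar I)$ is a tame group with no fixed point in $I$. Let $R$ be the subgroup of elements of $K$ that are the identity near both ends of $I$. The slopes at the ends embed $K/R$ in $\ZZ^2$. We assume that $R\neq1$. The letter $\Delta$ always denotes a compact subinterval of $I$.

\begin{lemma}\label{dyn}
There is a nonempty closed invariant set $\Lambda\subset I$, without isolated points, such that the following hold.
\begin{enumerate}
\item Any $\Delta$ can be moved by $K$ into any open interval that meets $\Lambda$.
\item A normal subgroup of $K$ either fixes $\Lambda$ pointwise or has no fixed point in $I$. The subgroup $R$ has no fixed point in $I$.
\item The group $K^0$ of elements of $K$ that agree on every $\Delta$ with some element of $R$ has finite index in $K$.
\item For every $\Delta$, the group $\Fix(\Delta)$ has no fixed points in $I$ near the ends of $I$.
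\end{enumerate}
\end{lemma}

\begin{proof}
Take $1\ne h\in R$, and let $x$ and $x'$ be the infimum and supremum of its support. If $gx>x'$, the elements $h$ and $ghg^{-1}$ show that $(x,gx)$ is independent. So the points of $Kx$ beyond $x'$ lie in finitely many $K_x$-orbits, and one of these accumulates at $\sup I$. Hence $K_x$ has a last fixed point $b$ in $I$. Let $\Lambda$ be the closure of $Kb$ in $I$. Any $\Delta$ can be moved to the right of $b$ by $K$, and then into $(b,b+\varepsilon)$ by $K_x$. This gives (1). It follows that $\Lambda$ has no isolated points and lies in the closure of every orbit, which gives the first part of (2). If $R$ fixed $\Lambda$, then $K$ would act on $Kb$ through an abelian group, and $K_x$ would fix all of $Kb$. This contradicts the choice of $b$.

Now choose a new $h\in R$ that moves a point of $\Lambda$, and let $z=\inf(\Lambda\cap\supp h)$. Then $h$ fixes $z$, the set $\Lambda$ accumulates at $z$ from the right, and we may assume that the right slope of $h$ at $z$ is greater than $1$. Call the components of $I\setminus\Lambda$ gaps. If there is a gap ending at $z$, let $z_0$ be its left endpoint; otherwise let $z_0=z$. Since $\Lambda$ accumulates at $z_0$ from the left, $h$ is the identity just to the left of $z_0$, and so it has a singular point $x\in[z_0,z]$. The point $z$ is the first point of $[x,\sup I)$ at which $\Lambda$ accumulates from the right, so $K_x\le K_z$. To the left of $z_0$, the support of $h$ lies in finitely many gaps.

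Suppose that $gz_0>\sup\supp h$, so that $g^{-1}x<z_0$. If $h$ is the identity near $g^{-1}x$, then $(x,gx)$ is independent. Otherwise $g^{-1}x$ lies in the closure of one of those gaps, and $g^{-1}z$ is its right endpoint. Therefore
\begin{equation}\label{cosets}
\{g\in K: gz_0>\sup\supp h\}\text{ lies in finitely many double cosets }K_zgK_z.
\end{equation}

Let $P$ be the group of elements of $K$ that are the identity just to the right of $z$. The quotient $K_z/P$ is infinite cyclic, so $\langle P,h\rangle$ has finite index in $K_z$. Given $g\in P$ and $\Delta$, by (1) there is $u\in K$ such that $g$ is the identity on $u\Delta$. Then $gu^{-1}g^{-1}u\in R$ agrees with $g$ on $\Delta$. So $\langle P,h\rangle\le K^0$, and $K_z$ has finite image in the abelian group $K/K^0$. By (2), the set in \eqref{cosets} meets every coset of $R$. This proves (3).

By \eqref{cosets}, some $K_z$-orbit accumulates at $\sup I$, so $K_z$ has no fixed points near $\sup I$. The same is true of its finite index subgroup $\langle P,h\rangle$, and hence of $P$, because $h\in R$. Let $V=[z,z+\varepsilon]$ with $(z,z+\varepsilon]\subset\supp h$. For $u\in P$ and large $n$, the element $h^nuh^{-n}$ lies in $\Fix(V)$, and outside $\supp h$ it moves the same points as $u$. So $\Fix(V)$ has no fixed points near $\sup I$. By (1), $\Fix(\Delta)$ contains a conjugate of $\Fix(V)$. The same argument with left and right exchanged applies to $\inf I$.
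\end{proof}

A compact interval $A\subset I$, possibly a point, is \emph{detachable} if for every neighborhood $U$ of $A$ and every $\Delta$ there is $u\in\Fix(A)$ with $uU\supset\Delta$. A point $y\in I$ is \emph{right-free} if, whenever $y_0<y<y_1$ in $I$, the group $\Fix([y_0,y])$ moves $y_1$ arbitrarily close to $\sup I$. Left-free points are defined symmetrically. All these notions are $K$-invariant.

\begin{lemma}\label{detach}
There is a detachable interval whose interior meets $\Lambda$. If there is no right-free point, then two distinct detachable intervals are either disjoint, or one lies in the interior of the other.
\end{lemma}

\begin{proof}
Let $V\subset I$ be a compact interval whose interior meets $\Lambda$. By Lemma \ref{dyn}(4), choose $a<\min V$ which $\Fix(V)$ moves arbitrarily close to $\inf I$, and then $b>\max V$ which $\Fix([a,\max V])$ moves arbitrarily close to $\sup I$. Let $B=[a,b]$. Given $\Delta$, choose $u_2\in\Fix(V)$ with $u_2a<\min\Delta$, and then $u_1\in\Fix([a,\max V])$ with $u_2u_1b>\max\Delta$. Thus $\Fix(V)$ can stretch $B$ over any $\Delta$.

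Take $g_0$ with $g_0B\subset V$. By conjugation, there is $g\in\Fix(g_0V)$ with $g^{-1}g_0B\supset B$, so that $gB\subset V$. The interval $A=\bigcap_{n\ge0} g^nB$ contains $g_0V$. Every neighborhood of $A$ contains some $g^nB$, and this can be stretched over any $\Delta$ by $\Fix(g^nV)\le\Fix(A)$. So $A$ is detachable.

For the second statement, observe the following. If $[a_1,a_2]$ is detachable and $K_{a_2}$ moves $a_1$ arbitrarily close to $\inf I$, then $[y,a_2]$ is detachable for points $y$ arbitrarily close to $\inf I$, and so $a_2$ is right-free. Now suppose that two detachable intervals $[a_1,a_2]$ and $[b_1,b_2]$ violate the conclusion. If $a_1\neq b_1$, we may assume that $a_1<b_1\le a_2\le b_2$, and the observation applies by means of $\Fix([b_1,b_2])$. Otherwise $a_2\ne b_2$, and the symmetric argument gives a left-free point $w$. By Lemma \ref{dyn}(1) we may take $w$ in the interior of $A$. Then the observation applies to $A$ by means of $\Fix([w,\max A])$.
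\end{proof}

We now define an invariant family of intervals, called \emph{vertices}. If there is a right-free point (the \emph{line case}), the vertices are the intervals $[y,\sup I)$ such that $\Lambda$ accumulates at $y\in I$ from the left. Otherwise (the \emph{tree case}), they are the detachable intervals. From now on, an \emph{end} of a subinterval of $I$ means an endpoint that lies in $I$. In both cases we have:
\begin{enumerate}
\item[(V1)] Two distinct vertices are disjoint, or one lies in the interior of the other.
\item[(V2)] Any two points of $I$, possibly equal, lie in a smallest vertex.
\item[(V3)] Every neighborhood of a vertex in $I$ contains a larger vertex. The ends of a vertex are limits of points of $\Lambda$ lying outside it.
\end{enumerate}
These are clear in the line case. In the tree case, every $\Delta$ lies in a vertex by Lemmas \ref{dyn}(1) and \ref{detach}, and the intersection of a chain of detachable intervals is detachable. This gives (V2). For (V3), use $\Fix(A)$ to pull a large vertex, containing points of $\Lambda$ on both sides of $A$, into a given neighborhood of $A$.

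The union of the vertices properly contained in a vertex $A$ is open. Its components are the \emph{children} of $A$, and each child is an increasing union of vertices. Let $Z_A$ be the complement in $A$ of its children. This is the set of points whose smallest vertex is $A$. The sets $Z_A$ are compact and form an invariant partition of $I$, and each gap of $\Lambda$ lies in one of them. In the line case, $Z_A$ is a point or the closure of a gap, and $A$ has the single child $(\max Z_A,\sup I)$.

By (V1), an element that fixes an end of a vertex preserves that vertex. Applying this to the vertices that approximate a vertex from outside, or a child from inside, we obtain:
\begin{enumerate}
\item[(V4)] If $g\in K$ is the identity just outside one end of a vertex $A$, then $gA=A$ and $g$ is the identity just outside every end of $A$. If $g$ is the identity just inside one end of a child $c$, then $gc=c$ and $g$ is the identity just inside every end of $c$.
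\end{enumerate}

\section{Cutting and straightening}

Let $N\le R$ be normal in $K$. Let $\widehat N$ be the group of elements of $F(\bar I)$ that are the identity near the endpoints of $I$ and agree on every $\Delta$ with some element of $N$. For a vertex $A$, let $N(A)$ be the group of elements of $N$ that are the identity just outside the ends of $A$. It is normal in $K_A$. If $g$ preserves an interval $U$, we write $g_U$ for the map equal to $g$ on $U$ and to the identity elsewhere.

\begin{lemma}\label{cut}
If $g\in N(A)$, then $g_A\in\widehat N$. If $g\in N$ is the identity just inside the ends of a child $c$, then $g_c\in\widehat N$. If $N$ moves a point of $\Lambda$, then $\widehat N=\widehat R$.
\end{lemma}

\begin{proof}
Let $U$ be an open interval containing $A$ such that $g$ is the identity on $U\setminus A$. In the tree case, choose $u\in\Fix(A)$ with $uU\supset\Delta$. Then $ugu^{-1}$ agrees with $g_A$ on $\Delta$. In the line case, there is a right-free point $w\in U\setminus A$, by (V3) and Lemma \ref{dyn}(1). Choose $y_0<w$ to the left of $\Delta$ and $\supp g$, and $u\in\Fix([y_0,w])$ moving $\min A$ beyond $\Delta$. Then $ugu^{-1}$ agrees with $g\,g_A^{-1}$ on $\Delta$. This proves the first statement. The second follows, since $g_c=g_B$ for a large vertex $B\subset c$.

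For the third, let $r\in R$ and $\Delta\supset\supp r$. By Lemma \ref{dyn}(2), some $n\in N$ moves $\Delta$ off itself. Then $rnr^{-1}n^{-1}\in N$ agrees with $r$ on $\Delta$.
\end{proof}

The next lemma shows that cutting is harmless for word lengths.

\begin{lemma}\label{return}
For a family of elements $h\in N$, if $|h|_{\widehat R,\widehat N}=O(n)$, then $|h|_{R,N}=O(n)$.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_k$ be the letters used, and let $\Delta_0$ contain their supports. Choose successively $g_i'$, in $R$ or in $N$ according to the kind of letter, agreeing with $g_i$ on $\Delta_{i-1}$, and then $\Delta_i\supset\Delta_{i-1}\cup\supp g_i'$. The elements $g_i^{-1}g_i'$ are supported in the disjoint sets $\Delta_i\setminus\Delta_{i-1}$. So they generate an abelian group $Q$ that commutes with all the $g_j$. Replacing each $g_i$ by $g_i'$ in a balanced word for $h$ gives a balanced word for $hq$, where $q$ has length $O(n)$ in $Q$. Since $hq\in N$, we have $q\in N\cap Q$. Subgroups of a finitely generated abelian group are finitely generated and undistorted, so $q$ is a word of length $O(n)$ in a fixed finite subset of $N$.
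\end{proof}

Let $P\le K$, and consider a $P$-invariant set of children. In each orbit choose a child $c^\circ$, and an element $a\in P_{c^\circ}$ whose slope just inside the left end of $c^\circ$ generates the group of all such slopes. Take $a=1$ if this group is trivial. An increasing affine map of an interval onto itself is the identity. So we can choose $\rho_c\in P$ with $\rho_c(c^\circ)=c$ and $\rho_{c^\circ}=1$, in such a way that $\rho_{gc}=g\rho_c$ on $c^\circ$ whenever $g\in P$ is affine on $c$. The \emph{straightening} of $g\in P$ on $c$ is the map
$$g^c=\rho_{gc}\,a^m\rho_c^{-1}:c\longrightarrow gc,$$
where $m$ is chosen so that $g^c$ and $g$ have the same slope at the left end of $c$. From the definition and (V4) we get:
\begin{enumerate}
\item[(S1)] $(fg)^c=f^{gc}g^c$.
\item[(S2)] $g^c$ agrees with $g$ near the ends of $c$, and on all of $c$ if $g$ is affine on $c$.
\item[(S3)] If $g$ is the identity just inside an end of $c$, then $g^c$ is the identity.
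\end{enumerate}

Fix these choices for $P=R$ and the set of all children. Straightening $g\in R$ on a family of disjoint children changes it on only finitely many of them, by (S2). By Lemma \ref{cut}, applied to the elements $g^{-1}\rho_{gc}a^m\rho_c^{-1}$, the result lies in $\widehat R$.

Let $\psi_A(g)$ be the result of straightening $g$ on all the children of $A$. For $g\in R(A)$, put $[g]_A=\psi_A(g)_A$, which is in $\widehat R$ by Lemma \ref{cut}. By (S1), $\psi_A$ is a homomorphism on $R_A$, and
\begin{equation}\label{conj}
\psi_A(u)\,[g]_A\,\psi_A(u)^{-1}=[ugu^{-1}]_{uA}\qquad(u\in R).
\end{equation}
If $N$ fixes $\Lambda$ pointwise and $g\in N(A)$, then by (S3) the map $[g]_A$ equals $g$ on $Z_A$ and the identity elsewhere. It is the product of $g_A$ and finitely many $g_c^{-1}$, so it lies in $\widehat N$.

Next we define the groups used in the induction. Let $A$ be a vertex which is not a point. Make the choices above again, for $P=K_A$ and the children of $A$, with the following adjustment when $a\neq1$. In the tree case, by (V4), the maximal intervals of $c^\circ$ on which $a$ is the identity are compact with dyadic endpoints. We alter $a$ on them, within $F$, so that it has finitely many fixed points in $c^\circ$. This does not affect (S1)--(S3). In the line case, we let $A^*$ be $\bar A$ cut off at the first fixed point of $a$ beyond $\max Z_A$. In all other cases $A^*=\bar A$. Straightening on all the children of $A$ and restricting to $A^*$ defines a homomorphism
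$$\phi=\phi_A:K_A\longrightarrow F(A^*).$$

\begin{lemma}\label{vertex}
The group $\phi(K_A)$ is tame, and $\nu(\phi(K_A))<\nu(K)$. The subgroup $\phi(R_A)$ has finite index in it. For $g\in R_A$, the element $\phi(g)$ determines the restriction of $\psi_A(g)$ to $A$.
\end{lemma}

\begin{proof}
If $\phi(g)$ is the identity on an open subinterval of a child $c$, then $gc=c$, and by the adjustment $\phi(g)$ is the identity on $c\cap A^*$. So the singular points of $\phi(K_A)$ lie in $Z_A$. Near every point of $Z_A$, the maps $\phi(g)$ and $g$ agree on $A^*$. Hence singular points and independent pairs of $\phi(K_A)$ are also singular points and independent pairs of $K$. An element of $K$ that takes a point of $Z_A$ into $Z_A$ belongs to $K_A$, so distinct orbits remain distinct under $K$.

To see that $\nu$ drops, take a vertex $B$ whose interior meets $\Lambda$. Choose nontrivial $h_1,h_2\in R$, supported in compact intervals to the left of $B$ and in the interior of $B$, respectively. The infima of their supports form an independent pair of $K$, and no translate of $Z_A$ contains both points.

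An element of $K^0\cap K_A$ agrees near $Z_A$ with an element of $R$. The latter lies in $R_A$ and has the same image under $\phi$. So the second statement follows from Lemma \ref{dyn}(3). Finally, if $g\in R_A$ and $\phi(g)=1$, then $g$ fixes $Z_A$ pointwise and is the identity just inside the left end of each child. Thus $\psi_A(g)$ is the identity on $A$.
\end{proof}

We need one more straightening, which plays the role of the part of $g$ to the left of a point $p\in I$. Let $\mathcal F(p)$ be the set of those children of vertices containing $p$ that lie to the right of $p$. They are pairwise disjoint. For $g\in R$, let $\Theta(g,p)\in\widehat R$ be the result of straightening $g$ on $\mathcal F(p)$. By (S1),
\begin{equation}\label{cocycle}
\Theta(fg,p)=\Theta(f,gp)\,\Theta(g,p).
\end{equation}
For a vertex $A$ containing $p$, the \emph{right side} of $(A,p)$ is the set of points $x\ge p$ of $A$ that do not lie in a child of $A$ containing $p$. For fixed $p$, different vertices have disjoint right sides. On the right side of $(A,p)$ we have $\Theta(g,p)=\psi_A(g)$.

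\begin{lemma}\label{slide}
Let $e\in R$ be the identity on $[p,q]\subset I$, and let $A$ range over the vertices that contain $q$ but not $p$. Then $e\in R(A)$, and $[e]_A$ is supported in the right side of $(A,q)$. The elements $[e]_A$ commute with $\Theta(e,p)$, only finitely many are nontrivial, and
$$\Theta(e,q)=\Theta(e,p)\prod_A[e]_A.$$
\end{lemma}

\begin{proof}
We have $p<\min A\le q$, so the first two claims follow from (V4) and (S3).

A member of $\mathcal F(p)$ that does not contain $q$ either lies in $[p,q]$, where straightening changes nothing, or belongs to $\mathcal F(q)$. A member of $\mathcal F(q)$ which is not in $\mathcal F(p)$ is a child of one of the vertices $A$. If no member of $\mathcal F(p)$ contains $q$, then by (V2) there are no such vertices, and $\Theta(e,q)=\Theta(e,p)$.

Otherwise let $q\in c\in\mathcal F(p)$. The vertices $A$ are those that contain $q$ and lie in $c$. The maps $\Theta(e,p)$ and $\Theta(e,q)$ agree outside $c$, and the first is the identity on $c$ by (S3). The second is the identity on the part of $c$ to the left of $q$. By (V2), the rest of $c$ is the union of the right sides of the pairs $(A,q)$, and on each of these $\Theta(e,q)$ equals $[e]_A$. In the line case only one of these right sides is nonempty. In the tree case they are disjoint intervals preserved by $e$, so $e$ is affine, and hence the identity, on all but finitely many.
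\end{proof}

\section{Sweeps}

Let $S\subset F(J)$ be a finite symmetric set containing $1$, and let $E\subset J$ be finite. A \emph{sweep} of $h\in F(J)$ over $(S,E)$, of length $n$, is a sequence of pairs $(e_j,p_j)\in F(J)\times J$, for $0\le j\le n$, with the following properties:
\begin{itemize}
\item $p_j\in E$ and $e_jp_j\in E$ for all $j$;
\item $e_0=h$ is the identity to the left of $p_0$, and $e_n$ is the identity to the right of $p_n$;
\item each step is either a \emph{move} $(e,p)\to(s'es^{-1},sp)$ with $s,s'\in S$, or a \emph{slide} $(e,p)\to(e,q)$, where $p\le q$ and $e$ is the identity on $[p,q]$.
\end{itemize}
We write $e_j=\gamma_j'h\gamma_j^{-1}$, where $\gamma_j$ and $\gamma_j'$ are the products of the letters $s$ and $s'$ used up to time $j$. The points $\gamma_j^{-1}p_j$ form a nondecreasing sequence.

\begin{lemma}\label{sweepnorm}
Fix $S$ and $E$. If $h$ has a sweep of length $n$ over $(S,E)$, then $h$ is piecewise in $\langle S\rangle$ and $\|h\|=O(n+1)$.
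\end{lemma}

\begin{proof}
The points $\gamma_j^{-1}p_j$ divide $J$ into intervals on each of which $h$ agrees with some $(\gamma'_j)^{-1}\gamma_j$. This gives the first claim.

In each $F(J)$-orbit choose a point $p^\circ$, and for each $p$ in the orbit choose $\rho_p\in F(J)$ with $\rho_p(p^\circ)=p$. If $p^\circ$ is a non-dyadic interior point, let $a$ fix $p^\circ$ with a slope that generates the slopes of its stabilizer. Otherwise let $a=1$. Define $\theta(g,p)\in F(J)$ to be $g$ to the left of $p$ and $\rho_{gp}a^m\rho_p^{-1}$ to the right, where $m$ makes the slopes agree if $p$ is a non-dyadic interior point. Then $\theta$ satisfies the identity \eqref{cocycle}. A slide does not change $\theta(e_j,p_j)$, and a move multiplies it on each side by an element of a fixed finite set. Since $\theta(e_0,p_0)=1$ and $\theta(e_n,p_n)=e_n$, we get $\|e_n\|=O(n+1)$. The same bound follows for $h=(\gamma'_n)^{-1}e_n\gamma_n$.
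\end{proof}

\begin{lemma}\label{normsweep}
Let $K$ and $I$ be as in section 2. Fix $\Delta$ and a finitely generated subgroup $K_1\le K$. There are finite sets $S\subset R$ and $E\subset I$ such that every $h\in R$ which is supported in $\Delta$ and piecewise in $K_1$ has a sweep over $(S,E)$ of length $n=O(\|h\|)$, with $p_0\le\min\Delta$, $p_n\ge\max\Delta$ and $\gamma_n=\gamma'_n=1$. If $h$ fixes $\Lambda$ pointwise, then $\gamma_j=\gamma_j'$ at each slide for which $(p,q)$ meets $\Lambda$.
\end{lemma}

\begin{proof}
Call two standard intervals in $I$ \emph{$K$-equivalent} if an element of $K$ maps one affinely onto the other, and define $R$-equivalence in the same way. By Lemma \ref{dyn}(3), each $K$-class is a finite union of $R$-classes.

If a standard interval $D\subset I$ is bad for some element of $K_1$, then it is $K$-equivalent to an interval that is bad for a generator or its inverse. To see this, follow $D$ through the letters of a word until the first one for which it is bad. Suppose instead that $D$ is good for all of $K_1$. If $g\in K_1$ fixes a point of $D$, then $g$ is the identity on $D$, since all its powers are affine on $D$. So adjacent pieces of $h$ inside $D$ are restrictions of the same affine map, and $D$ is good for $h$. Hence the intervals in $I$ that are bad for $h^{\pm1}$ lie in finitely many $K$-classes, independent of $h$.

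Enlarge $\Delta$ so that it is a union of standard intervals of one length $2^{-m}$. Form a tree whose root is $\Delta$ and whose first level consists of these intervals. Keep halving each of them and its descendants until $h$ maps the interval affinely onto a standard interval of length at most $2^{-m}$. At most $\|h\|+2^m$ intervals are halved. Let $D_1,\dots,D_r$ be the leaves, from left to right. The same construction for $h^{-1}$ gives a second tree, with leaves $hD_1,\dots,hD_r$. By the previous paragraph, the nodes other than the roots lie in finitely many $R$-classes, independent of $h$. Choose a model interval in each of these classes.

Whenever an interval of the first level, or a half of a model, lies in one of these classes, choose an element of $R$ mapping it affinely onto its own model. Let $S$ consist of these elements, their inverses and $1$. Multiplying them along the path from the root, we obtain for each node $D$ an element $\gamma_D\in R$ that maps $D$ affinely onto its model. For the root we put $\gamma_\Delta=1$. The intervals $D_i$ and $hD_i$ have the same model, and $\gamma_{hD_i}h\gamma_{D_i}^{-1}$ is the identity on it.

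Start at $(h,\min\Delta)$. By moves, descend in the two trees to $D_1$ and $hD_1$, and then slide across their model. Travel in the trees to $D_2$ and $hD_2$, slide again, and continue in this way. After the last slide return to the roots. Each edge is crossed twice, so the length is $O(\|h\|)$. The common endpoint of two consecutive leaves is an endpoint or the midpoint of every node, other than the root, on the path between them. So we can take for $E$ the endpoints and midpoints of the models and the endpoints of the first level intervals.

Finally, if $h$ fixes $\Lambda$ pointwise and the interior of $D_i$ meets $\Lambda$, then $h$ is the identity on $D_i$, and $\gamma_{hD_i}=\gamma_{D_i}$.
\end{proof}

\section{The estimate of the word length}

For the induction to work, the estimate has to cover all normal subgroups, and groups that may not be finitely generated.

\begin{proposition}\label{estimate}
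Let $K\le F(J)$ be tame, let $N$ be a normal subgroup of $K$, and let $K_1\le K$ be finitely generated. For the elements $h\in N$ that are piecewise in $K_1$,
$$|h|_{K,N}=O(\|h\|).$$
\end{proposition}

\begin{proof}
We assume the statement for all tame groups with a smaller value of $\nu$.

\smallskip
\emph{Step 1: reductions.} Multiplying or conjugating $h$ by a word of length $O(\|h\|)$ in a fixed finite set keeps its norm $O(\|h\|)$. Whenever we do this, we add that finite set to the generators of $K_1$.

By Lemma \ref{orbitals}, $K$ has finitely many orbitals $I_1,\dots,I_k$. Its restriction to each $\bar I_i$ is tame, with no larger value of $\nu$. Suppose that the statement holds for these restrictions. Let $N_i$ be the normal subgroup of elements of $N$ that are trivial on $I_1,\dots,I_{i-1}$. If $h\in N_i$, apply the statement to the restrictions of $K$, $N_i$ and $h$ to $\bar I_i$, and lift the letters to $K$ and $N_i$. We get a balanced word $w$ of length $O(\|h\|)$ with $w^{-1}h\in N_{i+1}$. After $k$ steps we reach the identity. So we may assume that $J=\bar I$ for an orbital $I$.

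Define $R$ as in section 2. The image of $h$ in $K/R\le\ZZ^2$ has size $O(\|h\|)$. Multiplying $h$ by powers of at most two fixed elements of $N$, we may assume that $h\in R$, and replace $N$ by $N\cap R$. If $R=1$ we are done. Otherwise sections 2 and 3 apply.

Next we confine the support. Suppose that some element of $K$ is not the identity near $\inf I$. Then $\inf I$ is rational, and there are $t\in K$ and $y_0\in I$ with $ty>y$ on $(\inf I,y_0]$. The first breakpoint of $h$ is at distance at least $2^{-\|h\|}/C$ from $\inf I$, where $C$ is the denominator of $\inf I$. So $t^mht^{-m}$ is supported to the right of $y_0$ for some $m=O(\|h\|)$. If there is no such element, then $K_1$, and hence $h$, is already trivial on a fixed interval $(\inf I,y_0]$. Now do the same at $\sup I$, with an element $t'$. Since $R$ has no fixed points, we can multiply $t'$ by an element of $R$ to ensure that $t'y_0\ge y_0$, so the first bound is kept.

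Thus we may assume that $h$ is supported in a fixed compact interval, which lies in a vertex $B$. Take the sweep $(e_j,p_j)$ of length $n=O(\|h\|)$ given by Lemma \ref{normsweep}, with $\Delta$ so large that $p_0<\min B$. By Lemma \ref{return}, it is enough to prove that
\begin{equation}\label{goal}
|h|_{\widehat R,\widehat N}=O(n).
\end{equation}
By the last part of Lemma \ref{cut}, in proving \eqref{goal} we may assume that either $N=R$ or $N$ fixes $\Lambda$ pointwise.

\smallskip
\emph{Step 2: coordinates at the vertices.} Let $A$ be a vertex which is not a point. If $A$ has a child with the same supremum as $A$, let $z(A)$ be the left end of that child. Otherwise let $z(A)=\max A$. A \emph{flag} is a pair $\ff=(A,p)$ with $\min A\le p\le z(A)$, where $(A,p)$ and $(A,q)$ are identified if $p$ and $q$ lie in the same child of $A$. Let $b(\ff)$ be the last point of $Z_A$ that is at most $p$.

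If $p$ lies in a child $c$, then we are in the tree case, and $A\setminus c$ consists of two compact intervals, of which the right one is not a point. We say that $g\in R$ is \emph{regular} at such a flag if it has no breakpoint in $A\setminus c$. Regularity is preserved by composition and inversion. If $g$ is regular at $\ff$ and fixes $\ff$, then it is the identity near the right interval, and by (V4) also near the left one.

Choose a vertex $A^\circ$ in each $R$-orbit. By the last remark, we can choose for each flag $\ff=(A,p)$ an element $\tau_\ff\in R$ taking $A$ to $A^\circ$, so that
\begin{equation}\label{regular}
\phi(\tau_{g\ff}\,g\,\tau_\ff^{-1})=1\quad\text{whenever $g$ is regular at $\ff$}.
\end{equation}
Here $\phi=\phi_{A^\circ}$. Indeed, choose $\tau$ for one flag in each class of flags related by regular elements, and transport it to the others by regular elements.

Call a vertex $A$ \emph{exceptional} if it is the smallest vertex containing two points of $E$, possibly equal, or if there is a flag $(A,p)$, with $p\in E$ lying in a child, at which some $s\in S$ is not regular. For fixed $p$ the sets $A\setminus c$ are pairwise disjoint. So the set of exceptional vertices is finite, and it does not depend on $h$.

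\smallskip
\emph{Step 3: the sweep induced at a vertex.} For a vertex $A$ put $A_j=\gamma_jA$ and $A_j'=e_jA_j$. We say that $A$ \emph{enters} at time $i$ if $p_i\in A_i$ and $p_{i-1}\notin A_{i-1}$. This happens at most once, and the step leading to it is a slide. By Lemma \ref{slide}, $e_i\in R(A_i)$. Put
$$k_A=[e_i]_{A_i}.$$
In fact $e_i\in N(A_i)$. For if $N$ fixes $\Lambda$, then $\gamma_i=\gamma'_i$ by (V3) and Lemma \ref{normsweep}, so $e_i$ is a conjugate of $h$.

Consider an entering vertex with $k_A\ne1$. Then $A$ is not a point, and $p_i\le z(A_i)$ by (S3). The times $j$ at which $\ff_j=(A_j,p_j)$ is a flag form an interval $i\le j\le l$. Put $\ff_j'=e_j\ff_j$. Call such a time a \emph{visit} to $A$ if $A_j$ or $A_j'$ is exceptional, and let $n_A$ be the number of visits. Each time is a visit to a bounded number of vertices, so
\begin{equation}\label{visits}
\sum_An_A=O(n).
\end{equation}
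For $i\le j\le l$ define
$$\epsilon_j=\phi(\tau_{\ff'_j}\,e_j\,\tau_{\ff_j}^{-1}),\qquad \pi_j=\tau_{\ff_j}b(\ff_j),\qquad \pi_j'=\epsilon_j\pi_j=\tau_{\ff'_j}b(\ff_j').$$
We claim that these give a sweep of $\epsilon_i$ of length at most $2n_A$.

At time $i$ we have $\ff_i'=\ff_i$, and $\epsilon_i$ is the identity to the left of $\pi_i$. After time $l$, either there is a slide past $z(A_l)$ or the sweep of $h$ is over. In both cases $e_l$ is the identity from $p_l$ to a point beyond $z(A_l)$. Since $z(A_l)\in Z_{A_l}$, this gives $\ff_l'=\ff_l$, and by (S3) the element $\epsilon_l$ is the identity to the right of $\pi_l$.

A move from time $j$ to $j+1$ induces the move with letters
$$\phi(\tau_{s\ff_j}\,s\,\tau_{\ff_j}^{-1})\qquad\text{and}\qquad\phi(\tau_{s'\ff'_j}\,s'\,\tau_{\ff'_j}^{-1}).$$
By \eqref{regular}, the first letter is trivial unless $A_j$ is exceptional, and in that case it lies in a fixed finite set. The same holds for the second letter and $A_j'$.

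A slide from $p$ to $q$ changes nothing if $p$ and $q$ lie in the same child of $A_j$. Otherwise $A_j$ is the smallest vertex containing $p$ and $q$. Then it is exceptional, and $\ff'_j=\ff_j$ and $\ff'_{j+1}=\ff_{j+1}$. By (S3), $\epsilon_j$ is the identity between $\pi_j$ and $\tau_{\ff_j}b(\ff_{j+1})$. So we can slide to the latter point, and then make the move with both letters equal to $\phi(\tau_{\ff_{j+1}}\tau_{\ff_j}^{-1})$.

Omitting the trivial steps, we get a sequence of at most $2n_A$ steps. If there were no visit, we would have $\epsilon_i=1$, and so $k_A=1$ by Lemma \ref{vertex}. Hence there is a visit, and $A^\circ$ is one of finitely many vertices. The point $\pi_j$ lies in a fixed finite set whenever $A_j$ is exceptional. It changes only at such times, and its new value is again in a fixed finite set. The same is true of $\pi_j'$ and $A'_j$. Since $\pi_i=\pi_i'$ and there is a visit, all these points lie in a fixed finite set. This proves the claim, with finite sets that do not depend on $h$ or $A$.

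By Lemma \ref{sweepnorm}, $\|\epsilon_i\|=O(n_A)$, and $\epsilon_i$ is piecewise in a fixed finitely generated subgroup of $\phi(K_{A^\circ})$. It also lies in the normal subgroup $\phi(N(A^\circ))$. By Lemma \ref{vertex}, the induction hypothesis, and the remark on finite index in section 1,
$$|\epsilon_i|_{\phi(R_{A^\circ}),\,\phi(N(A^\circ))}=O(n_A).$$

Let $j$ be the first visit to $A$. If $A_j$ is exceptional, we say that $A$ is of the \emph{first kind} and put $\alpha=\gamma_j\gamma_i^{-1}$. Otherwise $A$ is of the \emph{second kind}, and $\alpha=\gamma'_j(\gamma_i')^{-1}$. Define
$$k_A^*=[\alpha e_i\alpha^{-1}]_{\alpha A_i}.$$
Either $j=i$, or $\alpha$ is regular at $\ff_i$. The flag $\alpha\ff_i$ is $\ff_j$ or $\ff_j'$, according to the kind, so $\tau=\tau_{\alpha\ff_i}$ lies in a fixed finite set. By \eqref{regular}, the element $g=\tau\alpha e_i\alpha^{-1}\tau^{-1}\in N(A^\circ)$ satisfies $\phi(g)=\epsilon_i$.

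In a balanced word for $\epsilon_i$, replace each letter $\phi(u)$, $u\in R_{A^\circ}$, by $\psi_{A^\circ}(u)$, and each letter $\phi(\kappa)$, $\kappa\in N(A^\circ)$, by $[\kappa]_{A^\circ}\in\widehat N$. The new word equals $\psi_{A^\circ}(g)$ on $A^\circ$ by Lemma \ref{vertex}, and it is the identity elsewhere because it is balanced. So it represents $[g]_{A^\circ}$. Applying \eqref{conj} with $u=\tau^{-1}$, we conclude that
\begin{equation}\label{local}
|k_A^*|_{\widehat R,\widehat N}=O(n_A).
\end{equation}

\smallskip
\emph{Step 4: the case where $N$ fixes $\Lambda$.} Here $h$ is the product of its restrictions to finitely many sets $Z_A$, extended by the identity, and these factors commute. Suppose that $h$ is nontrivial on $Z_A$. Then $A\subset B$, so there is a slide from $p$ to $q$, ending at some time $i$, with $p<\min A_i\le q$. At this slide $\gamma_i=\gamma_i'$. So $e_i=\gamma_ih\gamma_i^{-1}$ is nontrivial on $A_i$, which forces $q\in A_i$. Thus $A$ enters at time $i$, and the corresponding factor of $h$ is $\gamma_i^{-1}k_A\gamma_i$.

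If $j$ is the first visit to $A$, this factor equals $\gamma_j^{-1}k_A^*\gamma_j$ or $(\gamma_j')^{-1}k_A^*\gamma_j'$, according to the kind. Multiply the factors of each kind in order of increasing $j$. The conjugating words telescope to a total length $O(n)$, and they cancel freely when the $k_A^*$ are deleted. Now \eqref{goal} follows from \eqref{visits} and \eqref{local}.

\smallskip
\emph{Step 5: the case $N=R$.} The vertex $B$ lies in a member of $\mathcal F(p_0)$, so $\Theta(e_0,p_0)=1$ by (S3). Also $\Theta(e_n,p_n)=h$. We follow the sweep, keeping a factorization
$$\Theta(e_j,p_j)=X_j'\,f_j\,X_j,$$
in which all three factors are initially trivial. Here $X_j$ has one factor for each vertex $A$ of the first kind that has entered, at a time $i$, but has not yet been visited. This factor is $[\beta e_i\beta^{-1}]_{A_j}$ with $\beta=\gamma_j\gamma_i^{-1}$, and it is supported in the right side of $(A_j,p_j)$. These right sides are disjoint, so the factors of $X_j$ commute. The element $X_j'$ is the analogous product for the second kind, with $\gamma'$, $A_j'$ and $e_jp_j$ in place of $\gamma$, $A_j$ and $p_j$.

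At a move, put
$$f_{j+1}=\Theta(s',e_jp_j)\,f_j\,\Theta(s,p_j)^{-1},$$
and conjugate $X_j$ by $\Theta(s,p_j)$ and $X_j'$ by $\Theta(s',e_jp_j)$. The factorization is preserved by \eqref{cocycle}. The factors of $X_j$ keep the required form by \eqref{conj}, because $\Theta(s,p_j)$ agrees with $\psi_{A_j}(s)$ on the right side of $(A_j,p_j)$. The same applies to $X'_j$.

At a slide, the flags of the vertices not yet visited do not change, and neither do their right sides. By Lemma \ref{slide}, $\Theta(e_j,p_j)$ is multiplied by the elements $k_A$ of the entering vertices. These commute with it and with one another. So we can put those of the first kind into $X_{j+1}$, and the others into $X'_{j+1}$.

Finally, as soon as a vertex $A$ is visited, its factor equals $k_A^*$. We commute it next to $f_j$ and absorb it into $f_j$.

At the end all these vertices have been visited, so $h=f_n$. This is a product of at most $2n$ elements $\Theta(s,p)^{\pm1}$, with $s\in S$ and $p\in E$, and of the elements $k_A^*$. Since $\widehat N=\widehat R$, the estimate \eqref{goal} follows from \eqref{visits} and \eqref{local}.
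\end{proof}

\section{Finitely presented subgroups}

A finitely generated subgroup $H$ of a finitely generated group $G$ is quasi-isometrically embedded, or undistorted, exactly when $|h|_H\le C|h|_G+C$ for some constant $C$ and all $h\in H$.

Write a finitely generated group as $L/M$, with $L$ free of finite rank. It is of type $FP_2$ if and only if there is a finite set $W\subset M$ such that $M$ is generated by $[M,M]$ and the conjugates of $W$ in $L$. In particular, finitely presented groups are of type $FP_2$. We also use the theorem of Brin and Squier (\cite{BrS}) that $F$ has no non-abelian free subgroup.

\begin{lemma}\label{tame}
Let $G$ be a group of type $FP_2$ with no non-abelian free subgroup. The image of any homomorphism $G\to F$ is tame.
\end{lemma}

\begin{proof}
Write $G=L/M$ and choose $W$ as above. The group $L$ acts on $[0,1]$ through $F$. For $u\in L$ and $0<x<1$, let $\delta(u,x)$ be the base $2$ logarithm of the ratio of the right and left slopes of $u$ at $x$. Then $\delta(uv,x)=\delta(u,vx)+\delta(v,x)$. Every singular point is a breakpoint, so it lies in the orbit of a breakpoint of a generator. Hence there are finitely many orbits of singular points.

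Let $\langle\xi,\eta\rangle$ be a free group of rank two. For a free generator $s$ of $L$ and a pair $o=(x,y)$, put
$$\beta(s,o)=\xi^{\delta(s,x)}\eta^{\delta(s,y)},$$
and extend this to $L$ by the rule $\beta(uv,o)=\beta(u,vo)\beta(v,o)$. The exponent sums of $\beta(u,o)$ are $\delta(u,x)$ and $\delta(u,y)$.

Let $Y$ be the finite set of points $x$ such that, in computing $wx$ for some $w\in W$, one of the letters is applied at one of its breakpoints. If $w\in W$ and $x\notin Y$, then $\beta(w,(x,y))$ is a power of $\eta$, with exponent $\delta(w,y)=0$. Similarly, it is trivial if $y\notin Y$.

Suppose that the orbit of $o$ misses $Y\times Y$. Then the homomorphism $\beta(\cdot,o):L_o\to\langle\xi,\eta\rangle$ kills all the conjugates of $W$. So the image of $M$ is a perfect subgroup of a free group, and is trivial. We obtain a homomorphism $G_o\to\langle\xi,\eta\rangle$. If $o$ were independent, its image would contain elements with exponent sums $(a,0)$ and $(0,b)$, where $ab\ne0$. The image would then be a non-abelian free group, and it would lift to $G$. So every orbit of independent pairs meets the finite set $Y\times Y$.
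\end{proof}

\begin{theorem}\label{main}
Every subgroup of $F$ of type $FP_2$, and in particular every finitely presented subgroup, is quasi-isometrically embedded in $F$. More generally, this holds for every finitely generated tame subgroup of $F$.
\end{theorem}

\begin{proof}
By Lemma \ref{tame} and the theorem of Brin and Squier, subgroups of type $FP_2$ are tame. Let $H$ be finitely generated and tame. By Proposition \ref{estimate} with $K=N=K_1=H$, every $h\in H$ is a word of length $O(\|h\|)$ in a fixed finite subset of $H$. Since $\|h\|\le C(|h|_F+1)$, the result follows.
\end{proof}

If a finitely generated group $G$ is embedded in $F$, then $|g|_F\le C|g|_G$ for all $g\in G$. So the theorem passes to $G$.

\begin{corollary}
Let $G$ be a finitely generated group that embeds in $F$. Every injective homomorphism from a group of type $FP_2$ to $G$ is a quasi-isometric embedding. In particular, for all $m,n\ge0$, every subgroup of $F$ isomorphic to $F^m\times\ZZ^n$ is quasi-isometrically embedded.
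\end{corollary}

Since Lemma \ref{tame} does not require the homomorphism to be injective, we also obtain a restriction on the finitely presented covers of distorted subgroups.

\begin{corollary}
Every finitely presented group that maps onto a distorted subgroup of $F$ contains a non-abelian free subgroup.
\end{corollary}

\end{document}
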